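\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}

\title[A discrete Brunn--Minkowski inequality]{A sharp discrete Brunn--Minkowski inequality in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A,B \subseteq \mathbb{R}^2$ be finite sets, neither of which lies on a line, and let $\tr(A)$ be the number of triangles in a triangulation of the convex hull of $A$ with vertex set $A$. We show that
\[ \tr(A+B)^{1/2} \geq \tr(A)^{1/2} + \tr(B)^{1/2}, \]
and we determine all cases of equality. This proves a conjecture of Matolcsi and Ruzsa. We also prove a stronger conjecture of B\"or\"oczky, Matolcsi, Ruzsa, Santos and Serra on mixed subdivisions.
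\end{abstract}

\maketitle

\section{Introduction}

Given finite sets $A, B \subseteq \mathbb{R}^d$, we write
\[ A + B = \{ x + y \ | \ x \in A, y \in B \} \quad \text{and} \quad A - B = \{ x-y \ | \ x \in A, y \in B \}, \]
and we use $\dim(A)$ for the dimension of the affine span of $A$. Lower bounds for the sizes of these sets in terms of $|A|$, $|B|$ and the dimension have a long history (see \cite{Fr1973}, \cite{FHU1990}, \cite{Ru1994}, \cite{GG2001}). For difference sets, Mudgal \cite{Mu2021} showed that $|A-A| \geq (2d-2-o(1))|A|$ when $\dim(A)=d$, and the sharp coefficient $2d-2+1/(d-1)$ was then obtained by Conlon and Lim \cite{CL2021} and by Mudgal \cite{Mu2022}. Such estimates are discrete relatives of the Brunn--Minkowski inequality. However, they are governed by very thin sets, and they lose the factor $2^d$ of the continuous theory. It is therefore natural to seek a notion of volume for finite sets that satisfies the Brunn--Minkowski inequality exactly. In this paper, we show that the notion proposed by Matolcsi and Ruzsa in the plane has this property.
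\par

We write $[A]$ for the convex hull of $A$. Let $A \subseteq \mathbb{R}^2$ be a finite set with $\dim(A)=2$, let $A^{\circ}$ be the set of points of $A$ in the interior of $[A]$, and let $b(A)$ be the number of points of $A$ on the boundary of $[A]$. A \emph{triangulation of $A$} is a triangulation of $[A]$ whose vertex set is $A$. By Euler's formula, each of these has
\begin{equation} \label{euler}
 \tr(A) = b(A) + 2|A^{\circ}| - 2 = 2|A| - b(A) - 2
\end{equation}
triangles. Our main result is the following.

\begin{theorem} \label{main}
Let $A, B \subseteq \mathbb{R}^2$ be finite sets with $\dim(A) = \dim(B) = 2$. Then
\begin{equation} \label{bm}
 \tr(A+B)^{1/2} \geq \tr(A)^{1/2} + \tr(B)^{1/2},
\end{equation}
and consequently,
\begin{equation} \label{card}
 |A+B| \geq |A| + |B| - 1 + \sqrt{\tr(A)\tr(B)}.
\end{equation}
\end{theorem}

Inequality \eqref{bm} was conjectured by Matolcsi and Ruzsa (see \cite{BH2015} and \cite[Conjecture 1]{BMRSS}). B\"or\"oczky and Hoffman \cite{BH2015} and B\"or\"oczky, Matolcsi, Ruzsa, Santos and Serra \cite{BMRSS} proved it when $[A]=[B]$, when $B$ is obtained from $A$ by adding one point, when $|B|=3$, and when neither set has interior points. Inequality \eqref{card} was proved by Gardner and Gronchi \cite[Theorem 7.2]{GG2001} when $A$ and $B$ are saturated in the same lattice. Here $A$ is \emph{saturated} in a lattice $\Lambda$ if $A = [A] \cap \Lambda$.
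\par

We deduce Theorem \ref{main} from a geometric statement. Given triangulations $T_A$ of $A$ and $T_B$ of $B$, a corresponding \emph{mixed subdivision} is a face-to-face subdivision of $[A+B]$ into the following polygons: one translate of each triangle of $T_A$ by a point of $B$, one translate of each triangle of $T_B$ by a point of $A$, and some parallelograms, each the sum of an edge of $T_A$ and an edge of $T_B$. Our second result confirms \cite[Conjecture 5]{BMRSS}.

\begin{theorem} \label{mixed}
Let $A, B \subseteq \mathbb{R}^2$ be finite sets with $\dim(A) = \dim(B) = 2$. Then there are triangulations of $A$ and $B$ and a corresponding mixed subdivision with at least $\sqrt{\tr(A)\tr(B)}$ parallelograms.
\end{theorem}

This was known when $|B|=3$ and when neither set has interior points \cite[Theorems 7 and 8]{BMRSS}. The triangulations cannot be prescribed in advance \cite[Proposition 6]{BMRSS}.
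\par

We also solve the inverse problem. We call a set \emph{exceptional} if it consists of the vertices $z, z', z''$ of a triangle together with points $z+\delta, z+2\delta, \dots, z+r\delta$ in the interior of that triangle, where $r \geq 1$.

\begin{theorem} \label{equal}
Let $A, B \subseteq \mathbb{R}^2$ be finite sets with $\dim(A) = \dim(B) = 2$. Equality in \eqref{bm} is equivalent to equality in \eqref{card}. It holds if and only if, after translating $A$ and $B$, one of the following occurs.
\begin{enumerate}
\item There are a lattice $\Lambda$, a convex polygon $P$ with vertices in $\Lambda$, and natural numbers $p,q$ such that $A = pP \cap \Lambda$ and $B = qP \cap \Lambda$.
\item The sets $A$ and $B$ are equal and exceptional.
\end{enumerate}
\end{theorem}

The case $[A]=[B]$ is \cite[Theorem 2]{BMRSS}, and our proof uses that result for $A=B$. Taking $B=-A$ in Theorems \ref{main} and \ref{equal}, we obtain the following estimate for difference sets.

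\begin{Corollary}
Let $A \subseteq \mathbb{R}^2$ be a finite set with $\dim(A)=2$. Then
\[ |A-A| \geq 3|A| + |A^{\circ}| - 3, \]
with equality if and only if a translate of $A$ is saturated in some lattice and $[A]$ is centrally symmetric.
\end{Corollary}

Without the term $|A^{\circ}|$, this is the planar inequality of Freiman, Heppes and Uhrin \cite{FHU1990}, whose extremal sets were found by Stanchescu \cite{St1998}. We remark that when $d \geq 3$, the number of simplices depends on the triangulation, and we make no claim in that setting.
\par

As in \cite{Fr1973}, \cite{Ru1994} and \cite{Mu2021}, we remove extreme points and count the sums that disappear. The new ingredient is a random process that removes the convex layers of a set at a uniform rate in every direction. We run independent processes of this kind on $A$ and $B$, at speeds chosen so that they finish together. This averaging is related to the argument of Grynkiewicz and Serra \cite{GS2010}, who slice both sets by parallel lines. Closed layers have no endpoints, and this allows us to avoid any boundary loss. For lattice polygons, the duration of our process is modelled on the level introduced by Haase and Schicho \cite{HS2009}.
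\par

The paper is organised as follows. In \S2, we relate the removal of points to sumsets and to mixed subdivisions. We construct the random process and prove Theorems \ref{main} and \ref{mixed} in \S3. In \S4, we reduce Theorem \ref{equal} to Proposition \ref{struct}, which we prove by induction in \S5 and \S6.

\section{Preliminaries}

From now on, $A,B,X,Y,Z$ denote finite, non-empty subsets of $\mathbb{R}^2$. We call $X$ \emph{collinear} if $\dim(X) \leq 1$, and in that case we put $X^{\circ} = \emptyset$. For a non-zero vector $\nu$, we write
\[ h_X(\nu) = \max_{x \in X} \langle x, \nu \rangle, \qquad X^{\nu} = \{ x \in X \ | \ \langle x, \nu \rangle = h_X(\nu) \}, \qquad e_X(\nu) = |X^{\nu}| - 1. \]
A \emph{direction} is a unit vector, and all sums over $\nu$ run over directions. We extend our earlier definitions to all $X$ by setting
\[ b(X) = \sum_{\nu} e_X(\nu) \quad \text{and} \quad \tr(X) = 2|X| - b(X) - 2. \]
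Thus a collinear set has $b(X) = 2|X|-2$ and $\tr(X)=0$. We also write
\[ D(X,Y) = |X+Y| - |X| - |Y| + 1, \]
which is the planar case of Bihan's discrete mixed volume \cite{Bi2016}. We will often use the elementary fact that $D(X,Y) \geq 0$, and that when $|X|, |Y| \geq 2$, equality holds only for arithmetic progressions with a common difference. Since $(X+Y)^{\nu} = X^{\nu} + Y^{\nu}$, we have $e_{X+Y} \geq e_X + e_Y$. Hence
\begin{equation} \label{ident}
\begin{split}
 \tr(X+Y) - \tr(X) - \tr(Y) & = 2D(X,Y) - \big( b(X+Y) - b(X) - b(Y) \big) \\
 & \leq 2D(X,Y).
\end{split}
\end{equation}
In particular, \eqref{bm} implies \eqref{card}.
\par

A non-empty set $X' \subseteq X$ is a \emph{convex subset} of $X$ if $X' = X \cap [X']$. For such a subset, the \emph{gain} of the step from $X$ to $X'$ against $Y$ is
\[ G(X,X';Y) = \sum_{\nu \, : \, h_{X'}(\nu) < h_X(\nu)} e_Y(\nu). \]
A \emph{peeling} of $(X,Y)$ is a sequence of pairs of sets that starts at $(X,Y)$ and ends at a pair of singletons, where each step deletes from one of the two sets a vertex of its convex hull. The gain of a peeling is the sum of the gains of its steps, each taken against the current value of the other set. We write $\mu(X,Y)$ for the largest gain of a peeling of $(X,Y)$. Like $D$, the function $\mu$ is symmetric and non-negative.

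\begin{lemma} \label{mono}
Let $F$ be either $\mu$ or $D$, and let $X'$ be a convex subset of $X$. Then
\[ F(X,Y) \geq F(X',Y) + G(X,X';Y). \]
\end{lemma}

\begin{proof}
If $X' \neq X$, then some vertex of $[X]$ is not in $X'$. Thus we can reach $X'$ by deleting vertices one at a time. If $h_{X'}(\nu) < h_X(\nu)$, then the support function drops in direction $\nu$ during at least one of these steps. We may therefore assume that $X' = X \setminus \{x\}$, where $x$ is a vertex of $[X]$. For $F = \mu$, the inequality now follows from the definition.
\par

For $F=D$, we note that the directions with $\langle x, \nu \rangle > h_{X'}(\nu)$ form a non-empty open arc $I$ contained in an open half-circle. The faces $Y^{\nu}$ with $\nu \in I$ form a simple path along the boundary of $[Y]$, containing $1 + \sum_{\nu \in I} e_Y(\nu)$ points of $Y$. If $\nu \in I$ and $y \in Y^{\nu}$, then $\langle x+y, \nu \rangle > h_{X'+Y}(\nu)$, and so $x+y \notin X'+Y$. Hence $|X+Y| \geq |X'+Y| + 1 + G(X,X';Y)$, as required.
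\end{proof}

The next lemma turns a peeling into a mixed subdivision. It combines two standard constructions, the placing triangulation \cite[Chapter 4]{DRS2010} and the Cayley trick \cite{HRS2000}.

\begin{lemma} \label{cayley}
Let $\dim(A) = \dim(B) = 2$. Then there are triangulations of $A$ and $B$ and a corresponding mixed subdivision with exactly $\mu(A,B)$ parallelograms. Moreover,
\begin{equation} \label{trmu}
 \tr(A+B) \geq \tr(A) + \tr(B) + 2\mu(A,B),
\end{equation}
and if equality holds, then $b(A+B) = b(A) + b(B)$.
\end{lemma}

\begin{proof}
We write $C(X,Y) = (X \times \{0\}) \cup (Y \times \{1\}) \subseteq \mathbb{R}^3$. Reading an optimal peeling backwards, we build $C(A,B)$ one point at a time, and each new point lies outside the convex hull of the earlier ones. We triangulate as we go. If the new point raises the dimension, we join it to every existing simplex. Otherwise, we join it to the boundary simplices in the facets that it lies strictly beyond. At each stage, this gives a triangulation of the current convex hull in which all the current points are vertices.
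\par

We call a tetrahedron \emph{mixed} if it has two vertices at each height. We claim that the number of mixed tetrahedra created in a step equals the gain of that step. By symmetry, we may suppose that $(x,0)$ is added to $C(X',Y)$, and we put $X = X' \cup \{x\}$.
\par

Suppose first that $\dim C(X',Y) = 3$. The new point is not strictly beyond a horizontal facet. The remaining facets are $[C((X')^{\nu}, Y^{\nu})]$, where $e_{X'}(\nu) + e_Y(\nu) > 0$, and $(x,0)$ is strictly beyond such a facet precisely when $\langle x, \nu \rangle > h_{X'}(\nu)$. The triangulation of this facet uses all of its points, and so it has exactly $e_Y(\nu)$ triangles with two vertices at height $1$. This proves the claim in this case. If the dimension rises from $2$ to $3$, then $X'$ and $Y$ lie on parallel lines and $x$ is off the first line, so both quantities equal $|Y|-1$. If $\dim C(X,Y) \leq 2$, both quantities vanish.
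\par

The final triangulation thus has $\mu(A,B)$ mixed tetrahedra. It induces triangulations of $A$ and $B$ on the horizontal facets, and each of their triangles lies in exactly one tetrahedron. Slicing at height $1/2$ and dilating by $2$, we obtain a corresponding mixed subdivision, whose parallelograms come from the mixed tetrahedra.
\par

Let $S \subseteq A+B$ be its vertex set. Cutting each parallelogram in two, we see that $\tr(S) = \tr(A) + \tr(B) + 2\mu(A,B)$. Our description of the non-horizontal facets gives $e_S = e_A + e_B$. As $[S] = [A+B]$, formula \eqref{euler} shows that $\tr(A+B) \geq \tr(S)$, with equality only if $S = A+B$. The lemma follows.
\end{proof}

For Theorem \ref{equal}, we will need three further results. The first is Pick's theorem, in the form that a two-dimensional set $X \subseteq \mathbb{Z}^2$ satisfies $\tr(X) \leq 2\area[X]$, with equality if and only if $X$ is saturated in $\mathbb{Z}^2$. The second is Lawson's theorem \cite{La1972} (see also \cite[\S3.4]{DRS2010}). It states that any two triangulations of a planar set are connected by \emph{flips}, where a flip exchanges the diagonals of a strictly convex quadrilateral formed by two adjacent triangles. The third is the following case of \cite[Theorem 2]{BMRSS}.

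\begin{lemma} \label{double}
Let $\dim(Z)=2$. Then $\tr(Z+Z) = 4\tr(Z)$ if and only if $Z$ is exceptional or a translate of $Z$ is saturated in some lattice.
\end{lemma}

\section{Proof of Theorems \ref{main} and \ref{mixed}}

By Lemma \ref{cayley} and \eqref{ident}, both theorems follow from the inequality
\begin{equation} \label{goal}
 \mu(A,B) \geq \sqrt{\tr(A)\tr(B)}.
\end{equation}
\par

A \emph{flow} of $X$ of \emph{length} $\ell \geq 0$ is a random, decreasing, right-continuous family $(X_u)_{0 \leq u \leq \ell}$ of convex subsets of $X$, with $X_0 = X$, that has the following two properties.
\begin{enumerate}
\item[(F1)] For each fixed $u$, the family almost surely does not jump at time $u$.
\item[(F2)] For each direction $\nu$ and each interval $I \subseteq [0,\ell]$, the expected number of times $u \in I$ at which $h_{X_u}(\nu)$ drops is at least the length of $I$.
\end{enumerate}
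The \emph{profile} of the flow is the function $f(u) = \mathbb{E}\, b(X_u)$. A \emph{monotone path} is a polygonal path in the plane along which both coordinates are non-decreasing.

\begin{lemma} \label{path}
Let $(X_u)$ and $(Y_v)$ be independent flows with lengths $m,n$ and profiles $f,g$, and let $F$ be either $\mu$ or $D$. If $\Gamma$ is a monotone path in $[0,m] \times [0,n]$ from $(u_0,v_0)$ to $(u_1,v_1)$, then
\begin{equation} \label{line}
 \mathbb{E}\, F(X_{u_0}, Y_{v_0}) - \mathbb{E}\, F(X_{u_1}, Y_{v_1}) \geq \int_{\Gamma} \big( g(v)\, du + f(u)\, dv \big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider a segment, which we parametrise affinely as $(u(t), v(t))$ with $0 \leq t \leq 1$. By (F1) and independence, the families $X_{u(t)}$ and $Y_{v(t)}$ almost surely never jump together. Applying Lemma \ref{mono} at each jump, we see that the left hand side of \eqref{line} is at least the expected total gain of the jumps.
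\par

Let $N_{\nu}(J)$ be the expected number of $t \in J$ at which $h_{X_{u(t)}}(\nu)$ drops. By (F2), the measure $N_{\nu}$ is at least $(u_1-u_0)\,dt$. By independence, the jumps of the first family have expected total gain
\[ \sum_{\nu} \int_0^1 \mathbb{E}\, e_{Y_{v(t)}}(\nu) \, dN_{\nu}(t) \geq (u_1-u_0) \int_0^1 g(v(t))\, dt = \int_{\Gamma} g(v)\, du. \]
Only finitely many directions contribute to this sum. In the same way, the jumps of the second family contribute at least $\int_{\Gamma} f(u)\, dv$.
\end{proof}

It remains to find flows with large profiles.

\begin{Proposition} \label{flow}
Every finite, non-empty set $X \subseteq \mathbb{R}^2$ has a flow whose length $\ell$ and profile $f$ satisfy
\begin{equation} \label{vol}
 2\int_0^{\ell} f(u)\, du \geq \tr(X).
\end{equation}
\end{Proposition}

Indeed, take independent flows of this kind for $A$ and $B$, with lengths $m,n$ and profiles $f,g$. By \eqref{vol}, we have $m,n>0$. Applying Lemma \ref{path} to the diagonal from $(0,0)$ to $(m,n)$, we get
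\begin{equation} \label{chain}
\begin{split}
 F(A,B) & \geq \mathbb{E}\, F(A_m,B_n) + \frac{m}{n} \int_0^n g(v)\,dv + \frac{n}{m} \int_0^m f(u)\,du \\
 & \geq \frac{m}{2n} \tr(B) + \frac{n}{2m} \tr(A) \geq \sqrt{\tr(A)\tr(B)}.
\end{split}
\end{equation}
With $F=\mu$, this is \eqref{goal}.

\begin{proof}[Proof of Proposition \ref{flow}]
We use induction on $|X|$. If $X$ is collinear, we take $\ell=0$. If $X$ consists of three non-collinear points, we take $\ell = 1/3$, and we jump to a uniformly chosen point of $X$ at an independent uniform time in $[0,1/3]$. Each face $X^{\nu}$ has at most two points, and so the support function drops in direction $\nu$ with probability at least $1/3$. This gives (F2). The profile falls linearly from $3$ to $0$, and both sides of \eqref{vol} equal $1$.
\par

Next, suppose that $X^{\circ} \neq \emptyset$. We jump from $X$ to $X^{\circ}$ at a uniform time in $[0,1]$, and from time $1$ onwards we follow a flow of $X^{\circ}$ given by the induction hypothesis. The first jump lowers the support function in every direction, and so (F2) holds. Since $|X| - |X^{\circ}| = b(X)$, we have
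\begin{equation} \label{layer}
 2\int_0^1 f(u)\,du = b(X) + b(X^{\circ}) = \tr(X) - \tr(X^{\circ}),
\end{equation}
and \eqref{vol} follows.
\par

We are left with the case when $\dim(X)=2$, $X^{\circ} = \emptyset$ and $k = |X| \geq 4$. Here $b(X)=k$ and $\tr(X) = k-2$. A \emph{split} of $X$ is a pair of vertices of $[X]$ such that both open boundary arcs between them meet $X$. A split exists, since either $[X]$ has two non-adjacent vertices, or some side contains three points of $X$. We fix a split, and we let $S_1,S_2$ be the sets of points of $X$ on the two open arcs. Each of these is the intersection of $X$ with an open half-plane or an open segment, and so is a convex subset of $X$. We also have $|S_1| + |S_2| = k-2$.
\par

Choose $i \in \{1,2\}$ uniformly, and jump from $X$ to $S_i$ at an independent uniform time in $[0,1/2]$. Every face $X^{\nu}$ lies in one of the two closed arcs, and hence misses $S_1$ or $S_2$. Thus the support function drops in direction $\nu$ with probability at least $1/2$, and (F2) holds on $[0,1/2]$.
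\par

By induction, $S_i$ has a flow that satisfies \eqref{vol}. Let $\ell_i$ be its length and $\beta_i$ the mean value of its profile, where $\beta_i = b(S_i)$ if $\ell_i=0$. Then $2\ell_i\beta_i \geq \tr(S_i)$. We put $L = (\ell_1+\ell_2)/2$ and $\ell = 1/2+L$. During $[1/2, \ell]$, we follow the flow of the chosen set $S_i$, rescaled linearly to last for time $L$. If $\ell_i=0$, this means that we stay at $S_i$. When $L>0$, the expected number of drops per unit time in any direction is at least $\ell_1/(2L) + \ell_2/(2L) = 1$, and so we have a flow. Using the identity $b(S_i) + \tr(S_i) = 2|S_i|-2$, we find that
\begin{equation} \label{split}
\begin{split}
 2\int_0^{\ell} f(u)\,du & = \frac{k}{2} + \frac{b(S_1) + b(S_2)}{4} + \frac{(\ell_1+\ell_2)(\beta_1+\beta_2)}{2} \\
 & \geq \frac{k}{2} + \frac14 \sum_{i=1}^2 \big( b(S_i) + \tr(S_i) \big) + \frac{\ell_1\beta_2 + \ell_2\beta_1}{2} \\
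 & = k - 2 + \frac{\ell_1\beta_2 + \ell_2\beta_1}{2}.
\end{split}
\end{equation}
This proves Proposition \ref{flow}, and with it Theorems \ref{main} and \ref{mixed}.
\end{proof}

We call a flow \emph{standard} if it arises from this construction, for some choice of splits. A standard flow has a continuous, piecewise linear profile and ends at a collinear set. Its length is zero if and only if it starts at a collinear set.

\section{Proof of Theorem \ref{equal}}

We call a pair $(A,B)$ of two-dimensional sets \emph{extremal} if equality holds in \eqref{card}, that is, if $D(A,B) = \sqrt{\tr(A)\tr(B)}$. For such a pair, \eqref{bm} and \eqref{ident} imply that equality holds in \eqref{bm} and that
\begin{equation} \label{add}
 e_{A+B} = e_A + e_B.
\end{equation}
Conversely, equality in \eqref{bm} forces equality in \eqref{trmu}, by \eqref{goal}. Lemma \ref{cayley} then gives $b(A+B) = b(A)+b(B)$, and the pair is extremal by \eqref{ident}. Thus our task is to classify the extremal pairs. For an extremal pair, the number $\sqrt{\tr(A)/\tr(B)} = D(A,B)/\tr(B)$ is rational, and we write it as $p/q$ in lowest terms.
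\par

Let $T$ be a triangulation of a set $Z$. We allow $Z$ to be collinear, in which case $T$ consists of the points of $Z$ and the segments between consecutive points. For $k \in \mathbb{N}$, we write $k * T$ for the set of all sums of $k$ vertices, not necessarily distinct, of a single cell of $T$. Cutting the $k$-th dilate of each triangle into $k^2$ congruent triangles, we see that
\begin{equation} \label{dil}
 h_{k*T} = k h_Z, \qquad e_{k*T} = k e_Z, \qquad \tr(k*T) = k^2 \tr(Z).
\end{equation}
If $\tau$ is a triangle of $T$, then any point of $k*T$ in $k\tau$ is a sum of $k$ vertices of $\tau$. If $\dim(Z)=2$ and $Z$ is saturated in $\Lambda$, then the edges of each triangle generate $\Lambda$, and so $k*T = k[Z] \cap \Lambda$.
\par

It follows that the pairs in part (1) of Theorem \ref{equal} satisfy $A+B = (p+q)P \cap \Lambda$ and give equality in \eqref{bm}. The pairs in part (2) give equality by Lemma \ref{double}. For the converse, we will prove the following.

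\begin{Proposition} \label{struct}
Let $(A,B)$ be an extremal pair, with $p,q$ as above. Then there is a triangulation $T$ of a two-dimensional set $Z$ such that, after translating $A$ and $B$, we have $A = p*T$ and $B = q*T$.
\end{Proposition}

\subsection{}
We first deduce Theorem \ref{equal} from Proposition \ref{struct}. We have $(p+q)*T \subseteq A+B$. These sets have the same convex hull, and by \eqref{dil} and equality in \eqref{bm}, they have the same value of $\tr$. Hence
\begin{equation} \label{sumT}
 p*T + q*T = (p+q)*T.
\end{equation}
\par

Suppose that two triangles $xyz$ and $xyw$ of $T$ have a convex union. We claim that
\begin{equation} \label{quad}
 z + w \in \{2x, \, x+y, \, 2y\}.
\end{equation}
The point $z+w+(p+q-2)x$ lies in $p*T+q*T$, and also in the $(p+q)$-th dilate of the union. By \eqref{sumT}, it is a sum of $p+q$ vertices of one of the two triangles, say $xyz$. We measure height from the line $xy$, with $z$ at height $1$ and $w$ at height $-\eta<0$. Then $1-\eta$ is a non-negative integer, and so $\eta=1$ and $z+w = 2x + j(y-x)$ for some integer $j$. By convexity, the midpoint of $z$ and $w$ lies between $x$ and $y$, and \eqref{quad} follows.
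\par

In particular, every flip of $T$ takes place in a parallelogram, and hence changes none of the sets $k*T$. By Lawson's theorem, these sets are the same for all triangulations of $Z$, and \eqref{quad} holds in all of them.
\par

Now let $z_0, \dots, z_r$ be the points of $Z$ on a segment joining two points of $Z$, listed in order. Let $y \in Z$ be closest to the line of this segment among the points off that line. For $0<i<r$, the triangles $z_{i-1}z_iy$ and $z_iz_{i+1}y$ contain no further points of $Z$, and so they belong to a common triangulation of $Z$. By \eqref{quad}, we have $z_{i-1}+z_{i+1} = 2z_i$. Thus $z_0+z_r$ has the form $2z_i$ or $z_i+z_{i+1}$. As $z_iz_{i+1}$ is an edge of some triangulation, we get $z_0+z_r \in 2*T$. Therefore $Z+Z = 2*T$, and Lemma \ref{double} applies.
\par

If a translate of $Z$ is saturated, we are in case (1). If $Z$ is exceptional and $p=q=1$, we are in case (2). Suppose finally that $Z$ is exceptional and, without loss of generality, that $p \geq 2$. We translate $Z$ so that the last point of its progression is $0$. This point has exactly three neighbours $v_1,v_2,v_3$ in $T$. After relabelling them, we have $\lambda_1v_1 + \lambda_2v_2 + v_3 = 0$ with $0 < \lambda_1,\lambda_2 \leq 1$. Since $v_1+v_2 \in p*T$ and $v_3 \in q*T$, the point
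\[ v_1+v_2+v_3 = (1-\lambda_1)v_1 + (1-\lambda_2)v_2 \]
lies in $(p+q)*T$. It also lies in the $(p+q)$-th dilate of the triangle $0v_1v_2$, and so $\lambda_1 = \lambda_2 = 1$. Hence $Z$ lies in the lattice generated by $v_1$ and $v_2$, and every triangle of $T$ has the same area as $0v_1v_2$. By Pick's theorem, $Z$ is saturated, and we are again in case (1).

\subsection{}
We now prepare for the proof of Proposition \ref{struct}. Let $(A,B)$ be extremal, and take any independent standard flows $(A_u)$ and $(B_v)$, with lengths $m,n$ and profiles $f,g$. We write $\Psi(u,v) = \mathbb{E}\, D(A_u,B_v)$. A monotone path is \emph{tight} if equality holds in \eqref{line} with $F=D$. Every subpath of a tight path is tight. Equality holds throughout \eqref{chain} with $F=D$, and so the diagonal is tight, and
\begin{equation} \label{eqs}
 \frac{m}{n} = \frac{p}{q}, \qquad \Psi(m,n) = 0, \qquad 2\int_0^m f = \tr(A), \qquad 2\int_0^n g = \tr(B).
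\end{equation}
\par

Consider an axis-parallel rectangle with two opposite corners on the diagonal, on which $f(u)$ and $g(v)$ are affine. The integrals in \eqref{line} along the two monotone paths around its boundary differ from the integral along the diagonal by $\pm(f'-g')/2$ times its area. As the diagonal is tight, we must have $f'=g'$. Hence $f(mt)/m - g(nt)/n$ is constant on $[0,1]$. By \eqref{eqs}, its integral is zero, and therefore
\begin{equation} \label{prop}
 f(mt)/m = g(nt)/n \qquad (0 \leq t \leq 1).
\end{equation}
\par

The flow of $A$ passes through the deterministic sets $A_0 = A$, $A_1 = A_0^{\circ}$, $A_2 = A_1^{\circ}$, and so on, until it reaches a set $A_{m_0}$ with $A_{m_0}^{\circ} = \emptyset$. We call this set the \emph{core} of $A$, and we define $n_0$ and the core $B_{n_0}$ in the same way. The next lemma applies equally to $A$ and $B$.

\begin{lemma} \label{core}
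Suppose that $R = B_{n_0}$ is two-dimensional. Then $g$ is affine on $[n_0,n]$, say with slope $-\sigma$, and one of the following holds.
\begin{enumerate}
\item[(a)] We have $|R|=3$, $n-n_0=1/3$, $\sigma=9$ and $g(n)=0$.
\item[(b)] The set $R$ consists of the vertices of a triangle and one further point on each side. Moreover, $n-n_0=2/3$, $\sigma=9$ and $g(n)=0$.
\item[(c)] We have $|R| \geq 4$, $n-n_0=1/2$, $\sigma=8$ and $g(n) = |R|-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $|R|=3$ gives (a), so let $k = |R| \geq 4$. By \eqref{layer} and \eqref{eqs}, every standard flow of $R$ gives equality in \eqref{vol}. Thus \eqref{split} shows that $\ell_1\beta_2 = \ell_2\beta_1 = 0$ for every split. Since $\beta_i>0$ unless $|S_i|=1$, there are two kinds of split. Either both $S_i$ are collinear and the flow has length $1/2$, or one is a singleton, the other is two-dimensional, and the flow is longer. Keeping the flow of $A$ fixed, we see that $n = qm/p$ does not depend on the split. Hence all splits are of the same kind. The first kind gives (c).
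\par

If all splits are of the second kind, then $k \geq 6$, and no side of $[R]$ has two points of $R$ in its relative interior. We label $R$ cyclically by $\mathbb{Z}/k\mathbb{Z}$, with $0$ a vertex. Of any two consecutive points, at least one is a vertex, and no two vertices differ by one of $3, \dots, k-3$. Thus $3$ is not a vertex, and so $2$ and $4$ are vertices. This forces $k=6$, and the vertices are exactly $0,2,4$. The profile falls linearly from $6$ to $3/2$ in time $1/2$, and then linearly to $0$ in time $1/6$. This is (b).
\end{proof}

It follows that the slope of $f$ can change only at integers $u \leq m_0$, and that of $g$ only at integers $v \leq n_0$. By \eqref{prop}, these changes occur together, at points $(u,v)$ of the diagonal. Such points are integer multiples of $(p,q)$. We set
\[ \mathcal{Q} = \begin{cases} [0,p] \times [0,q] & \text{if $p \leq m_0$ and $q \leq n_0$,} \\ [0,m] \times [0,n] & \text{otherwise.} \end{cases} \]
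On $\mathcal{Q}$, the functions $f(u)$ and $g(v)$ are affine with the same slope, and so the integral in \eqref{line} depends only on the endpoints of the path. As the diagonal is tight, \emph{every monotone path in $\mathcal{Q}$ is tight}.

\begin{lemma} \label{square}
Let $i,j$ be integers with $0 \leq i < m_0$ and $0 \leq j \leq n_0$, and suppose that $(i+1,j) \in \mathcal{Q}$. Then
\[ (A_i+B_j)^{\circ} = A_{i+1}+B_j \quad \text{and} \quad e_{A_i+B_j} = e_{A_i} + e_{B_j}. \]
The same holds with the roles of $A$ and $B$ exchanged. In particular, if $i<m_0$, $j<n_0$ and $(i+1,j+1) \in \mathcal{Q}$, then
\begin{equation} \label{swap}
 A_{i+1} + B_j = A_i + B_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
Tightness gives $D(A_i,B_j) - D(A_{i+1},B_j) = b(B_j)$, that is,
\[ |A_i+B_j| - |A_{i+1}+B_j| = b(A_i) + b(B_j). \]
On the other hand, $A_{i+1}+B_j \subseteq (A_i+B_j)^{\circ}$, while $e_{A_i+B_j} \geq e_{A_i}+e_{B_j}$ shows that $A_i+B_j$ has at least $b(A_i)+b(B_j)$ boundary points. Hence the inclusion and the inequality are both equalities.
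\end{proof}

We prove Proposition \ref{struct} by induction on $|A|+|B|$. The base case, which needs no induction hypothesis, is when $p>m_0$ or $q>n_0$.

\section{The Base Case}

Suppose that $p>m_0$ or $q>n_0$, so that $\mathcal{Q} = [0,m] \times [0,n]$. If both cores were collinear, then $(m_0,n_0) = (m,n)$ would be a positive integer multiple of $(p,q)$, which is impossible. If one of our sets has no interior points, we name it $B$. Otherwise, we let $B$ be a set whose core is two-dimensional. In either case, $R = B_{n_0}$ is two-dimensional, and $n_0=0$ or $m_0 \geq 1$.
\par

With $\sigma$ as in Lemma \ref{core}, we have
\[ f(u) = c + \sigma(m-u) \quad \text{and} \quad g(v) = c' + \sigma(n-v), \]
where $c/m = c'/n$. By \eqref{euler} and \eqref{eqs},
\begin{equation} \label{size}
 2|A| - 2 = \tr(A) + b(A) = (\sigma m^2 + 2cm) + (\sigma m + c).
\end{equation}
The path from $(0,n_0)$ through $(0,n)$ to $(m,n)$ is tight, and so
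\begin{equation} \label{DAR}
 D(A,R) = (n-n_0)\, b(A) + mc'.
\end{equation}
Our first aim is the following.

\begin{lemma} \label{trap}
After translating $A$ and $B$, the sets $A$, $R$ and $A+R$ are saturated in a common lattice.
\end{lemma}

\begin{proof}
We slice the sets by parallel lines, as in \cite{GS2010} and \cite{FGSS2012}. Given a family of parallel lines, let $U_0, \dots, U_M$ and $V_0, \dots, V_w$ be the non-empty \emph{rows} of $A$ and $R$, listed by increasing height. Note that $M,w \geq 1$. For each $0 \leq i \leq M$, the sets
\begin{equation} \label{hooks}
\begin{gathered}
 U_0+V_0, \ \dots, \ U_i+V_0, \qquad U_i+V_1, \ \dots, \ U_i+V_w, \\
 U_{i+1}+V_w, \ \dots, \ U_M+V_w
\end{gathered}
\end{equation}
lie at strictly increasing heights. Consequently,
\begin{equation} \label{hook}
 D(A,R) \geq i(|V_0|-1) + w(|U_i|-1) + (M-i)(|V_w|-1).
\end{equation}
\par

It suffices to find a family of lines for which \eqref{hook} is an equality for all $i$. Indeed, each list \eqref{hooks} is then the complete list of rows of $A+R$. Thus, for all $i$ and $j$, the set $U_i+V_j$ is the whole row with index $i+j$, and it has $|U_i|+|V_j|-1$ elements. Comparing endpoints in $U_{i+1}+V_j = U_i+V_{j+1}$, we see that the left endpoints of the rows of $A$, $R$ and $A+R$ form progressions with a common difference $\delta'$. The right endpoints also form progressions. As $A$ and $R$ are not collinear, each has a row with at least two points. Hence all rows are progressions with a common difference $\delta$. After translation, the three sets therefore consist of all the points of $\mathbb{Z}\delta + \mathbb{Z}\delta'$ in three trapezoids or triangles.
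\par

Suppose first that $\sigma=9$. Then $c=c'=0$, and Lemma \ref{core}, applied to $A$ if its core is two-dimensional, shows that $s=3m$ is an integer. Writing $r = 3(n-n_0) \in \{1,2\}$, we deduce from \eqref{size} and \eqref{DAR} that
\[ |A| = (s+1)(s+2)/2 \quad \text{and} \quad D(A,R) = rs. \]
We choose the rows so that $V_0$ lies along a side of $[R]$. Then $|V_0| = r+1$ and $w \geq r$, and so \eqref{hook} gives $|U_i| \leq s+1-i$. Comparing this with the value of $|A|$, we get $M=s$ and $|U_i| = s+1-i$ for all $i$. Hence \eqref{hook} is always an equality.
\par

Now suppose that $\sigma=8$. In the same way, $s=2m$ is an integer. With $k=|R|$, we have $c'=k-4$ and
\[ |A| = (s+1)(s+1+c/2) \quad \text{and} \quad D(A,R) = (ks+c)/2. \]
For a family of lines with $w=1$, the average of \eqref{hook} over $i$ is
\[ D(A,R) \geq \frac{(k-2)M}{2} + \frac{|A|}{M+1} - 1. \]
This is an equality if $M=s$. It is also an equality if $k=4$, since then $c=0$, and the right hand side is $M+1 + (s+1)^2/(M+1) - 2 \geq 2s = D(A,R)$. It therefore remains to find a family with $w=1$, which also has $M=s$ when $k>4$.
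\par

Let $k=4$, and suppose that $R$ cannot be covered by two parallel lines. Then $R$ is the vertex set of a convex quadrilateral. We order its points uniformly at random and delete the first three in turn. In each direction, the support function drops at least once with probability at least $1/2$. As $R$ has at least three rows, it drops at least twice with positive probability. Lemma \ref{mono} now gives $D(A,R) > b(A)/2$, contradicting \eqref{DAR}.
\par

Finally, let $k>4$, so that $c,c'>0$. The collinear sets $A_m$ and $B_n$ then take, with positive probability, values $A'$ and $B'$ that have at least two points each. Since $\Psi(m,n)=0$, we have $D(A',B')=0$, and so $A'$ and $B'$ lie on parallel lines. We take rows parallel to these lines. For every collinear $Y$, Lemma \ref{path} with the flow of $Y$ of length zero gives $D(A,Y) \geq m\, b(Y)$. But $\Psi(0,n) = m\,\mathbb{E}\, b(B_n)$ by tightness, and so equality holds for $Y=B'$. Adding $B'$ to each row of $A$, we obtain
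\[ M(|B'|-1) \leq D(A,B') = m\, b(B') = s(|B'|-1). \]
Thus $M \leq s$. Applying (F2) to the two directions normal to the rows, we also have $M \geq 2m=s$. The same upper bound with the roles of $A$ and $B$ exchanged shows that $B$ has at most $2n+1 = 2n_0+2$ rows. Each passage from $B_j$ to $B_{j+1}$ removes the top and bottom rows, and so $w=1$.
\end{proof}

After an invertible linear transformation, we may assume that the lattice in Lemma \ref{trap} is $\mathbb{Z}^2$. We write
\[ \mathcal{V}(X,Y) = \area[X+Y] - \area[X] - \area[Y] \]
for twice the mixed area. As $A$ is saturated, the usual formula for mixed areas \cite[\S5.1]{Sc2014} reads
\begin{equation} \label{mv}
 \mathcal{V}(A,Y) = \sum_{\nu} e_A(\nu)\, h_Y(\tilde{\nu}),
\end{equation}
where the sum is over the outer normals of the sides of $[A]$, and $\tilde{\nu}$ is the primitive integer vector in direction $\nu$. By Pick's theorem and \eqref{ident}, we have $\mathcal{V}(A,R) \leq D(A,R)$.
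\par

Suppose that $n_0 \geq 1$, and hence $m_0 \geq 1$. By \eqref{swap}, we have $A_1 + B_j = A + B_{j+1}$ for $0 \leq j<n_0$. Downward induction on $j$ shows that $B \subseteq \mathbb{Z}^2$. Now take two consecutive points of $A$ on a side with outer normal $\nu$, together with a point of $A_1$ closest to the line of that side. The resulting triangle contains no other lattice point, and so $h_A(\tilde{\nu}) - h_{A_1}(\tilde{\nu}) = 1$. Since $h_{B_j} - h_{B_{j+1}} = h_A - h_{A_1}$, formula \eqref{mv} gives
\[ \mathcal{V}(A,B_j) - \mathcal{V}(A,B_{j+1}) = b(A). \]
\par

Thus, whatever the value of $n_0$, we have $B \subseteq \mathbb{Z}^2$ and
\[ \mathcal{V}(A,B) \leq D(A,R) + n_0\, b(A) = D(A,B), \]
where the equality holds by tightness. Pick's theorem and the Brunn--Minkowski inequality now give
\[ \mathcal{V}(A,B) \leq \sqrt{\tr(A)\tr(B)} \leq 2\sqrt{\area[A]\area[B]} \leq \mathcal{V}(A,B). \]
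Hence $A$ and $B$ are saturated, and by the equality case of the Brunn--Minkowski inequality \cite[Theorem 7.1.1]{Sc2014}, their convex hulls are homothetic with ratio $p/q$. Moving a pair of corresponding vertices to the origin, we get $[A] = pP$ and $[B] = qP$ for some polygon $P$. As $p$ and $q$ are coprime, the vertices of $P$ lie in $\mathbb{Z}^2$. Any triangulation of $Z = P \cap \mathbb{Z}^2$ now satisfies the conclusion of Proposition \ref{struct}.

\section{The Inductive Step}

We now assume that $p \leq m_0$ and $q \leq n_0$, so that $\mathcal{Q} = [0,p] \times [0,q]$. We first describe the pair $(A_p,B_q)$. By \eqref{layer}, \eqref{eqs} and \eqref{prop}, we have
\[ \tr(A_p) = 2\int_p^m f = \frac{p^2}{q^2} \cdot 2\int_q^n g = \frac{p^2}{q^2} \tr(B_q). \]
As the diagonal is tight, it follows that
\[ D(A_p,B_q) = \frac{p}{2q}\tr(B_q) + \frac{q}{2p}\tr(A_p) = \sqrt{\tr(A_p)\tr(B_q)}. \]
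If $(p,q) \neq (m,n)$, then $(A_p,B_q)$ is a smaller extremal pair with the same ratio $p/q$, and the induction hypothesis applies to it. If $(p,q) = (m,n)$, then both sets are collinear and $D(A_p,B_q)=0$, while \eqref{prop} gives $(|A_p|-1)/p = (|B_q|-1)/q$. This common value is an integer, and the two sets are singletons or progressions with a common difference. In either case, after translating $A$ and $B$, we have
\[ A_p = p*T' \quad \text{and} \quad B_q = q*T', \]
where $T'$ is a triangulation of a possibly collinear set $Z'$. Moreover,
\begin{equation} \label{addall}
 e_{A_i+B_j} = e_{A_i} + e_{B_j} \qquad (0 \leq i \leq p, \ 0 \leq j \leq q).
\end{equation}
For $(i,j) \neq (p,q)$, this is Lemma \ref{square}. For $(i,j) = (p,q)$, it follows from \eqref{add} or from the description by progressions.
\par

By \eqref{swap} and \eqref{addall}, there are functions $\kappa$ and $\varepsilon$ such that
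\[ h_{A_i} - h_{A_{i+1}} = h_{B_j} - h_{B_{j+1}} = \kappa \quad \text{and} \quad e_{A_i} - e_{A_{i+1}} = e_{B_j} - e_{B_{j+1}} = \varepsilon \]
for all $0 \leq i<p$ and $0 \leq j<q$. By \eqref{dil}, we have $h_A/p = h_B/q = h_{Z'} + \kappa$. Thus the polygon $P = p^{-1}[A]$ equals $q^{-1}[B]$. It contains $P' = [Z']$ in its interior, since $\kappa>0$. Setting $e = e_{Z'}+\varepsilon$, we obtain
\begin{equation} \label{interp}
\begin{aligned}
 {[A_i]} & = (p-i)P + iP', & \qquad e_{A_i} & = (p-i)e + i e_{Z'}, \\
 {[B_j]} & = (q-j)P + jP', & \qquad e_{B_j} & = (q-j)e + j e_{Z'}.
\end{aligned}
\end{equation}
In particular, $e$ takes non-negative integer values.
\par

Let $\mathcal{N}$ be the set of directions with $e(\nu) + e_{Z'}(\nu) > 0$, and fix $\nu \in \mathcal{N}$. At least one of the faces $A_i^{\nu}$, and at least one of the faces $B_j^{\nu}$, has two or more points. By \eqref{addall}, all of these faces are therefore progressions with a common difference $\delta_{\nu}$, where we count singletons as progressions. The same is true of $(Z')^{\nu}$, because $A_p = p*T'$. By \eqref{interp}, the face of $P$ with outer normal $\nu$ is the convex hull of a progression $W_{\nu}$ with difference $\delta_{\nu}$ and $e(\nu)+1$ terms. We put
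\[ Z_{\nu} = W_{\nu} \cup (Z')^{\nu} \quad \text{and} \quad Z = Z' \cup \bigcup_{\nu \in \mathcal{N}} W_{\nu}. \]
\par

The boundaries of the polygons $(1-\theta)P + \theta P'$, for $0 \leq \theta<1$, partition $P \setminus P'$. Their sides are the segments $(1-\theta)[W_{\nu}] + \theta[(Z')^{\nu}]$ with $\nu \in \mathcal{N}$. Hence the trapezoids or triangles $[Z_{\nu}]$, together with $P'$, subdivide $P$. We choose a triangulation $T_{\nu}$ of each $Z_{\nu}$, and we combine these with $T'$ to get a triangulation $T$ of $Z$.
\par

The set $Z_{\nu}$ consists of two progressions with the same difference on distinct parallel lines, and so a translate of it is saturated in some lattice. It follows that $p*T_{\nu}$ is the union, over $0 \leq i \leq p$, of the progressions with difference $\delta_{\nu}$ and convex hull $(p-i)[W_{\nu}] + i[(Z')^{\nu}]$. By \eqref{interp}, these progressions are exactly the faces $A_i^{\nu}$. For $i<p$, the faces $A_i^{\nu}$ with $\nu \in \mathcal{N}$ cover $A_i \setminus A_{i+1}$. Therefore
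\[ p*T = A_p \cup \bigcup_{i=0}^{p-1} (A_i \setminus A_{i+1}) = A. \]
The same argument gives $q*T = B$. This completes the induction, and so proves Proposition \ref{struct} and Theorem \ref{equal}.

\begin{thebibliography}{99}

\bibitem{Bi2016}
F. Bihan, \emph{Irrational mixed decomposition and sharp fewnomial bounds for tropical polynomial systems}, Discrete Comput. Geom. \textbf{55} (2016), 907--933.

\bibitem{BH2015}
K. J. B\"or\"oczky and B. Hoffman, \emph{A note on triangulations of sumsets}, Involve \textbf{8} (2015), 75--85.

\bibitem{BMRSS}
K. J. B\"or\"oczky, M. Matolcsi, I. Z. Ruzsa, F. Santos and O. Serra, \emph{Triangulations and a discrete Brunn--Minkowski inequality in the plane}, Discrete Comput. Geom. \textbf{64} (2020), 396--426. Statements are numbered as in arXiv:1812.04117.

\bibitem{CL2021}
D. Conlon and J. Lim, \emph{Difference sets in $\mathbb{R}^d$}, arXiv:2110.09053.

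\bibitem{DRS2010}
J. A. De Loera, J. Rambau and F. Santos, \emph{Triangulations: structures for algorithms and applications}, Springer, Berlin, 2010.

\bibitem{Fr1973}
G. A. Freiman, \emph{Foundations of a structural theory of set addition}, Transl. Math. Monogr. \textbf{37}, Amer. Math. Soc., Providence, RI, 1973.

\bibitem{FGSS2012}
G. A. Freiman, D. Grynkiewicz, O. Serra and Y. V. Stanchescu, \emph{Inverse additive problems for Minkowski sumsets I}, Collect. Math. \textbf{63} (2012), 261--286.

\bibitem{FHU1990}
G. A. Freiman, A. Heppes and B. Uhrin, \emph{A lower estimation for the cardinality of finite difference sets in $\mathbb{R}^n$}, Number theory, Vol. I (Budapest, 1987), Colloq. Math. Soc. J\'anos Bolyai \textbf{51}, North-Holland, Amsterdam, 1990, 125--139.

\bibitem{GG2001}
R. J. Gardner and P. Gronchi, \emph{A Brunn--Minkowski inequality for the integer lattice}, Trans. Amer. Math. Soc. \textbf{353} (2001), 3995--4024.

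\bibitem{GS2010}
D. Grynkiewicz and O. Serra, \emph{Properties of two-dimensional sets with small sumset}, J. Combin. Theory Ser. A \textbf{117} (2010), 164--188.

\bibitem{HS2009}
C. Haase and J. Schicho, \emph{Lattice polygons and the number $2i+7$}, Amer. Math. Monthly \textbf{116} (2009), 151--165.

\bibitem{HRS2000}
B. Huber, J. Rambau and F. Santos, \emph{The Cayley trick, lifting subdivisions and the Bohne--Dress theorem on zonotopal tilings}, J. Eur. Math. Soc. \textbf{2} (2000), 179--198.

\bibitem{La1972}
C. L. Lawson, \emph{Transforming triangulations}, Discrete Math. \textbf{3} (1972), 365--372.

\bibitem{Mu2021}
A. Mudgal, \emph{Difference sets in higher dimensions}, Math. Proc. Cambridge Philos. Soc. \textbf{171} (2021), 467--480.

\bibitem{Mu2022}
A. Mudgal, \emph{New lower bounds for cardinalities of higher dimensional difference sets and sumsets}, Discrete Anal. (2022).

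\bibitem{Ru1994}
I. Z. Ruzsa, \emph{Sum of sets in several dimensions}, Combinatorica \textbf{14} (1994), 485--490.

\bibitem{Sc2014}
R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, Cambridge, 2014.

\bibitem{St1998}
Y. V. Stanchescu, \emph{On finite difference sets}, Acta Math. Hungar. \textbf{79} (1998), 123--138.

\end{thebibliography}

\end{document}
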